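\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exas}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Questions}
\newtheorem{sit}[thm]{}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{\Gamma}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\Env}{\operatorname{Env}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PL}{\operatorname{PL}}
\newcommand{\ML}{\operatorname{ML}}
\newcommand{\Cl}{\operatorname{Cl}^{\rm num}}

\title{Zariski decompositions on cusp singularities}
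\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper is about the following question:

\smallskip

\noindent {\it Does every Weil divisor on a log canonical singularity
have a Zariski decomposition, that is, an $\R$-Cartier nef envelope?}

\smallskip

The answer is positive for log terminal singularities and for
surfaces. We show that it is negative for isolated log canonical
threefold singularities. To this end we compute the nef envelopes on
Tsuchihashi cusps. If the cusp comes from a quadratic cone, its
numerical divisor classes are the measured geodesic laminations on a
hyperbolic surface, and the classes with a Zariski decomposition are
the weighted multicurves. For any other cone over a surface of genus
at least two, after a finite cover the decomposition fails on a whole
open cone of classes.
\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

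\section*{Introduction}

The ground field is $\C$. Boucksom, de Fernex and Favre \cite{BdFF}
attach to a Weil divisor $D$ on a normal variety $Y$ its nef envelope
$\Env(D)$. This is a $b$-divisor, which records the asymptotic orders
of vanishing of the sheaves $\cO_Y(kD)$ and serves as a pullback of
$D$. We say that $D$ has a {\em Zariski decomposition} if $\Env(D)$ is
determined by an $\R$-divisor on a single resolution of $Y$.

On a surface this is always so, since the envelope is Mumford's
pullback. It is also so on a log terminal variety, where the algebra
$\bigoplus_k\cO_Y(kD)$ is finitely generated by \cite{BCHM}. On a log
canonical variety finite generation can fail, already for a
non-torsion divisor of degree zero on the cone over an elliptic curve.
However, that divisor is numerically trivial, and its envelope is
Cartier. One may therefore ask whether the numerical statement
survives in the log canonical case. It does not.

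\begin{thm}\label{main1}
There are a threefold $Y$ with Cartier canonical divisor and a single
singular point, which is log canonical, and an integral Weil divisor
$D$ on $Y$ such that $\Env(D)$ is not $\R$-Cartier. Moreover, the same
holds for every $\R$-divisor whose numerical class lies in a certain
nonempty open cone.
\end{thm}

The singularity is a cusp in the sense of Tsuchihashi \cite{Ts}. It is
built from a convex cone $C\subseteq\R^3$ and a group
$\G\subseteq\SL_3(\Z)$ preserving $C$, where
$\Sigma=(C/\R_{>0})/\G$ is a closed surface of genus $g\ge2$. The space
$\Cl(Y)$ of numerical divisor classes at the cusp is $H^1(\G,M_\R)$,
where $M$ is the dual lattice. In Theorem \ref{crit} we identify the
nef envelope with the convex envelope of a function on $\partial C$.
This leads to the following dichotomy.

\begin{thm}\label{main2}
Let $Y$ be the cusp associated with $(C,\G)$, in the algebraic model
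of {\rm\ref{model}}.
\begin{enumerate}[\rm (a)]
\item If $C$ is a quadratic cone, then $\Cl(Y)$ is homeomorphic to the
space $\ML(\Sigma)$ of measured geodesic laminations, and a divisor has
a Zariski decomposition if and only if its lamination is a weighted
multicurve. These classes form a dense subset of measure zero.
\item If $C$ is not quadratic, then, after replacing $\G$ by a subgroup
of finite index, there is a nonempty open convex cone in $\Cl(Y)$ none
of whose classes has a Zariski decomposition.
\end{enumerate}
\end{thm}

We have not seen the question above in print in this form. It is the
local, log canonical case of the existence problem for Zariski
decompositions in higher dimensions. For that problem, Cutkosky
\cite{Cu} showed that real coefficients are needed. Nakayama
\cite[IV.2.10]{Na} found a big divisor on a fourfold with no
decomposition on any birational model. Lesieutre \cite{Le} gave a
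three-dimensional counterexample with an irrational class which is not
big, and Boucksom and Jonsson \cite{BJ} applied these constructions to
non-Archimedean Green's functions. As a by-product of the local results
we get an open set of big classes without Zariski decomposition on a
smooth projective threefold; see Corollary \ref{global}.

The convex geometry that we need comes from the theory of flat
spacetimes. For quadratic cones, the passage from a cohomology class to
a convex domain and to a lamination is due to Mess \cite{Me}. For other
cones, the invariant convex domains were studied by Nie and Seppi
\cite{NS}, and their bending laminations by Bobb and Farre \cite{BF}.
The convex functions of \S\ref{bv} and \S\ref{spiral} belong to this
circle of ideas. We prove what we use about them, except for Mess's
theorem. Our contribution is the link with nef envelopes and its
consequences.

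Section 1 recalls nef envelopes, and Section 2 describes cusps and
their divisors. The criterion is proved in Section 3. Quadratic cones
are treated in Section 4. Section 5 deals with the remaining cones and
completes the proofs of Theorems \ref{main1} and \ref{main2}.

\section{Nef envelopes and Zariski decompositions}

\subsection{The local setting}
Let $Y$ be a normal affine variety. All resolutions are taken to be
projective over $Y$. A {\em $b$-divisor} $G$ assigns a real number
$\ord_E(G)$ to each prime divisor $E$ over $Y$. Its {\em trace} on a
model of $Y$ is the part supported on the prime divisors of that model.
An $\R$-divisor on a resolution defines a $b$-divisor by pullback. Such
$b$-divisors are called {\em $\R$-Cartier}, and they are called
{\em nef} if the defining divisor is nef over $Y$.

\begin{defi}
The {\em nef envelope} $\Env(D)$ of an $\R$-divisor $D$ on $Y$ is the
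coefficientwise supremum of the nef $\R$-Cartier $b$-divisors with
trace $D$ on $Y$.
\end{defi}

For integral $D$ we have
$\ord_E\Env(D)=-\lim_k\frac1k\ord_E\cO_Y(kD)$, which is the definition
in \cite[\S2]{BdFF}. Indeed, each term of this sequence defines a nef
$\Q$-Cartier $b$-divisor with trace $D$, and by loc.\ cit.\ the limit
dominates every nef $b$-divisor with trace $D$.

We will use the negativity lemma \cite[Lemma 3.39]{KM} in the following
form: {\em a nef $\R$-Cartier $b$-divisor is at most the pullback of
its trace on any resolution.}

Suppose that $Y$ has a single singular point $y$, and let
$\pi:X\to Y$ be a resolution which is an isomorphism off $y$, with
exceptional prime divisors $E_i$. The space of {\em numerical classes}
is
$$\Cl(Y)=N^1(X/Y)\Big/\sum_i\R\,[E_i].$$
The class of $D$ is that of any $\R$-divisor $L$ on $X$ with
$\pi_*L=D$.

\subsection{The projective setting}\label{projset}
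Let $L$ be a big $\R$-divisor on a smooth projective variety $V$. A
{\em birational Zariski decomposition} of $L$ is a greatest element
among the $\R$-divisors $P\le L$ which are nef on some smooth
projective birational model of $V$. Here divisors are compared as
$b$-divisors. This is Fujita's definition. For big divisors it agrees
with those of Cutkosky--Kawamata--Moriwaki and of Nakayama; see
\cite[III.1.17]{Na}.

\section{Cusp singularities}

\subsection{Divisible cones}
We fix the following data for the rest of the paper.

\begin{sit}\label{conv} {\bf Convention.}
Let $N\simeq\Z^3$, let $M$ be the dual lattice, and let
$C\subseteq N_\R$ be an open convex cone whose closure contains no
line. We view $\Omega=C/\R_{>0}$ as a bounded convex plane domain. Let
$\G\subseteq\SL(N)$ be a torsion-free group which preserves $C$. It
acts freely and properly on $\Omega$. We assume that $\Sigma=\Omega/\G$
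is a closed surface of genus $g\ge2$. The action on $M_\R$ is
$\gamma m=m\circ\gamma^{-1}$.

By a {\em function} on $C$ we always mean a continuous function which
is positively homogeneous of degree one. We fix a norm on $N_\R$.
\end{sit}

\begin{sit}\label{hyp}
The following facts go back to Kuiper; see \cite[\S3]{Go}. The domain
$\Omega$ is strictly convex. Every $\gamma\ne1$ in $\G$ has eigenvalues
$\lambda_1>\lambda_2>\lambda_3>0$. There are corresponding eigenvectors
$e_1,e_2,e_3$ with $e_1,e_3\in\partial C$. Let $\ell_1,\ell_2,\ell_3$
be the dual basis. Then $\ell_3>0$ on $\bar C\setminus\R_{\ge0}e_1$.
The open chord of $\Omega$ joining $e_1$ and $e_3$ is the {\em axis} of
$\gamma$, and it projects to a closed geodesic of $\Sigma$. Distinct
axes have no endpoint in common, and the $\G$-orbit of any boundary
point is dense in $\partial\Omega$.
\end{sit}

\begin{exas}\label{exs}
1. Let $C$ be a component of $\{x^2+y^2<3z^2\}$. The form
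$x^2+y^2-3z^2$ is anisotropic over $\Q$. Hence any torsion-free
subgroup of finite index in the stabilizer of $C$ in $\SL_3(\Z)$
satisfies Convention \ref{conv}.

2. Kac and Vinberg \cite{KV} showed that the reflection group with the
non-symmetrizable Cartan matrix
$$\begin{pmatrix}2&-1&-1\\-2&2&-1\\-1&-1&2\end{pmatrix}$$
acts cocompactly on the projectivization of a convex cone which is not
quadratic. This group preserves a lattice, so it has a subgroup of
finite index which satisfies Convention \ref{conv}.
\end{exas}

\begin{lem}\label{decay}
A $\G$-invariant function on $C$ extends continuously by zero to
$\partial C$.
\end{lem}

\begin{proof}
Choose a compact set $K\subseteq C$ with $C=\R_{>0}\G K$. There is
$\varepsilon>0$ such that $v\pm\varepsilon w\in C$ for all $v\in K$ and
$\|w\|\le1$. Then $\gamma v\pm\varepsilon\gamma w\in C$ for all
$\gamma\in\G$. Since $\bar C$ contains no line, this gives
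$\|\gamma\|\le{\rm const}\cdot\|\gamma v\|$. So $\|\gamma v\|\to\infty$
uniformly in $v\in K$ as $\gamma$ leaves the finite subsets of $\G$.
For an invariant $f$ we conclude that
$f(\gamma v)/\|\gamma v\|=f(v)/\|\gamma v\|\to0$.
\end{proof}

\subsection{The construction}
We recall the construction of \cite{Ts}; see also \cite[\S4.2]{Od}.

\begin{sit}\label{fan}
Consider the minimum of all forms $m\in M$ which are positive on
$\bar C\setminus\{0\}$. It is a positive, concave, $\G$-invariant
function on $C$, and the minimum is locally finite. By Lemma
\ref{decay} its domains of linearity have compact images in $\Omega$.
Subdividing them as in \cite[Ch.\ I, II]{KKMS}, we obtain:
\begin{itemize}
\item a smooth, locally finite, $\G$-invariant fan $\cS$ with support
$C\cup\{0\}$, such that the closed star of every ray embeds in
$\Sigma$;
\item a positive $\G$-invariant function $\chi$, which is linear and
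integral on the cones of $\cS$ and strictly concave across each
two-dimensional cone ({\em wall}).
\end{itemize}

In the toric variety of $\cS$, let $\tilde X$ be the union of the toric
boundary and of the tube domain over $C$. The quotient $\tilde X/\G$ is
a complex manifold. It contains a compact simple normal crossing
divisor $E=\sum E_i$. The $E_i$ are smooth toric surfaces, indexed by
representatives $v_i$ of the orbits of primitive ray generators. The
divisor $E$ contracts to a normal isolated singularity, the {\em cusp}.
The standard logarithmic $3$-form of the torus is $\G$-invariant. Hence
the cusp is log canonical and has trivial canonical sheaf.

Put $F=\sum\chi(v_i)E_i$. Then $-F$ is ample on $E$, so the contraction
is the blowup of an ideal cosupported at the singular point.
\end{sit}

By \cite[Theorem 3.8]{Ar}, the completed local ring of the cusp is that
of a point $y$ on a normal affine variety $Y$. We may assume that $Y$
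is smooth off $y$. Blowing up the corresponding ideal gives a
resolution $\pi:X\to Y$ with the same formal neighborhood of $E$.

By a {\em subdivision} we mean a smooth, rational, $\G$-invariant
subdivision of $\cS$ whose toroidal modification $X'\to X$ is
projective. Every locally finite rational invariant subdivision can be
refined to such a one \cite{KKMS}. A primitive vector $v\in C\cap N$
defines a monomial divisorial valuation $\ord_v$, which depends only on
the orbit $\G v$.

\subsection{Divisors and piecewise linear functions}

\begin{defi}
Let $\tau\in Z^1(\G,M_\R)$ be a cocycle. A function $f$ on $C$ is
{\em $\tau$-equivariant} if
$$f\circ\gamma^{-1}=f+\tau_\gamma\qquad\mbox{for all }\gamma\in\G.$$
We write $\PL$ for the space of functions which are linear on the cones
of $\cS$ and equivariant for some cocycle.
\end{defi}

An element of $\PL$ is freely determined by its cocycle and its values
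at the $v_i$. So $\PL$ is finite-dimensional and defined over $\Q$.

Let $\sigma=\langle v_1,v_2\rangle$ be a wall, and let $v',v''$ be the
remaining generators of the two adjacent cones. We have
$v'+v''+b_1v_1+b_2v_2=0$ for some $b_1,b_2\in\Z$. The {\em bend} of
$\varphi\in\PL$ along $\sigma$ is
$$\varphi(v')+\varphi(v'')+b_1\varphi(v_1)+b_2\varphi(v_2).$$
It is the degree of the toric divisor $\sum\varphi(v)E_v$ on the double
curve $Z_\sigma$ corresponding to $\sigma$. The function $\varphi$ is
convex if and only if all its bends are nonnegative.

\begin{lem}\label{dict}
For each $\R$-divisor $L$ on $X$ there is a function
$\varphi_L\in\PL$, unique modulo $M_\R$, whose bend along every wall
$\sigma$ is $L\cdot Z_\sigma$. The resulting map
$N^1(X/Y)\to\PL/M_\R$ is injective. The divisor $L$ is nef over $Y$ if
and only if $\varphi_L$ is convex. The divisor $\sum a_iE_i$
corresponds to the invariant function with values $a_i$ at $v_i$.
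\end{lem}

\begin{proof}
The restriction of $L$ to the toric surface $E_i$ is equivalent to a
torus-invariant $\R$-divisor. So on the open star of each ray there is
a function with the required bends. For two adjacent rays these
functions have the same bend along the common wall, so they differ by a
linear form on the overlap. Since $\Omega$ is simply connected, after
adding linear forms they glue to a function $\varphi_L$. Its bends are
$\G$-invariant, hence each $\varphi_L\circ\gamma^{-1}-\varphi_L$ is
linear.

Every curve contracted by $\pi$ lies in some $E_i$, and the cone of
curves of $E_i$ is generated by double curves. This gives the
injectivity and the criterion for nefness. The last assertion is the
toric intersection formula.
\end{proof}

The lemma applies to subdivisions too, and pulling back $L$ does not
change $\varphi_L$.

\begin{sit}\label{model} {\bf The algebraic model.}
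An integral $\varphi\in\PL$ defines a toric divisor on $\tilde X$. The
characters $\tau_\gamma\in M$ give a $\G$-linearization of its line
bundle, which therefore descends to $\tilde X/\G$. By Artin
approximation \cite[Theorem 3.5]{Ar}, over an \'etale neighborhood of
$y$ there is an algebraic line bundle with the same restriction to $E$.
We replace $Y$ by an \'etale neighborhood on which this holds for a
basis of the lattice of integral functions. Then
$$N^1(X/Y)\simeq\PL/M_\R,\qquad \Cl(Y)\simeq H^1(\G,M_\R),$$
and every rational class has a positive multiple which is represented
by an integral Weil divisor. From now on $Y$ denotes such a model.
\end{sit}

\section{Nef envelopes on cusps: a convex criterion}

\subsection{Boundary values}\label{bv}

\begin{lem}\label{boundary}
Every $\tau$-equivariant function extends continuously to $\bar C$. Its
restriction $g_\tau$ to $\partial C$ depends only on $\tau$, and the
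dependence is linear.
\end{lem}

\begin{proof}
Two $\tau$-equivariant functions differ by an invariant one. By Lemma
\ref{decay} it suffices to treat one $\varphi\in\PL$. For $c\gg0$ the
function $f_1=\varphi-c\chi$ is convex, and $f_2=\varphi+c\chi$ is
concave. We regard them as functions on $\Omega$. Then $f_1$ is bounded
below, $f_2$ is bounded above, and $f_2-f_1\ge0$ tends to zero at the
boundary.

Fix $\xi\in\partial\Omega$ and a segment from an interior point to
$\xi$. By \cite[Theorem 7.5]{Ro}, $\liminf_{v\to\xi}f_1$ is the limit
of $f_1$ along this segment, and $\limsup_{v\to\xi}f_2$ is the limit of
$f_2$ along it. These two limits coincide. Since
$f_1\le\varphi\le f_2$, the function $\varphi$ has a finite limit at
$\xi$. Linearity is clear.
\end{proof}

For $v\in C$ we put
\begin{equation}\label{utau}
u_\tau(v)=\sup\{m(v)\ :\ m\in M_\R,\ \ m\le g_\tau\mbox{ on }
\partial C\}.
\end{equation}
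This is finite, because $v$ is a sum of two vectors of $\partial C$.
The set of forms in \eqref{utau} is stable under the affine action
$\gamma*m=\gamma m-\tau_\gamma$. So $u_\tau$ is convex and
$\tau$-equivariant. A convex function is the supremum of its linear
minorants. Hence {\em $u_\tau$ is the greatest convex
$\tau$-equivariant function.}

\begin{lem}\label{approx}
Let $\varphi\in\PL$ be $\tau$-equivariant, with all bends positive. For
every $v\in C$ and $\varepsilon>0$ there is a convex $\tau$-equivariant
function $f$, linear on the cones of a subdivision, such that
$f\ge\varphi$ and $f(v)>u_\tau(v)-\varepsilon$.
\end{lem}

\begin{proof}
Take a form in \eqref{utau} which nearly attains the supremum at $v$.
Subtract a small form which is positive on $\bar C\setminus\{0\}$, and
perturb the result. This gives $m\in M_\Q$ with $m<g_\tau$ on
$\partial C\setminus\{0\}$ and $m(v)>u_\tau(v)-\varepsilon$.

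Write $\varphi=\sum t_j\varphi_j$ as a convex combination of rational
elements of $\PL$ close to $\varphi$. We may assume that each
$\varphi_j$ is convex and that $m<\varphi_j$ on
$\partial C\setminus\{0\}$. Using the affine action defined by the
cocycle of $\varphi_j$, put
$$f_j=\max\Big(\varphi_j,\ \sup_{\gamma\in\G}\gamma*m\Big).$$
The set $\{m\ge\varphi_j\}$ has compact image in $\Omega$, and
$\{\gamma*m\ge\varphi_j\}$ is its translate by $\gamma$. So the
supremum is locally a finite maximum of rational linear forms. Thus
$f_j$ is convex, has the same cocycle as $\varphi_j$, and is linear on
the cones of a subdivision. The function $f=\sum t_jf_j$ has the
required properties.
\end{proof}

\subsection{The criterion}
Let $D$ be an $\R$-divisor on $Y$. Choose $L$ on $X$ with $\pi_*L=D$,
choose a function $\varphi_L$, and let $\tau$ be its cocycle. For a
$b$-divisor $P$ with trace $D$ and a primitive $v\in C\cap N$ put
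$$u_P(v)=\varphi_L(v)+\ord_v(P-L).$$

\begin{lem}\label{cartier}
If $P$ is $\R$-Cartier, then $u_P$ extends to a $\tau$-equivariant
function which is linear on the cones of a subdivision. If moreover $P$
is nef, then $u_P$ is convex.
\end{lem}

\begin{proof}
Let $P$ be determined on a resolution $W$ dominating $X$. Every divisor
on $W$ is a difference of two divisors which are relatively generated
over $X$. So $P-L$ is a real linear combination of $b$-divisors defined
by ideal sheaves on $X$. Consider a maximal cone of $\cS$ and the
corresponding triple point of $E$. On this cone, the order $\ord_v$ of
an ideal is the minimum of finitely many integral linear forms in $v$,
given by the exponents in the Taylor series of its generators. This
proves the first assertion.

Now let $P$ be nef. Choose a subdivision on whose cones $u_P$ is
linear, and let $X'$ be its model. The trace $P'$ of $P$ on $X'$
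corresponds to $u_P$ under Lemma \ref{dict}. We have to show that
$P'\cdot Z\ge0$ for each double curve $Z$ of $X'$.

Let $X''\to X'$ be the blowup of $Z$, with exceptional divisor $S$. As
$u_P$ is linear on the wall of $Z$, the trace $P''$ of $P$ on $X''$ is
the pullback of $P'$. We may assume that there is a morphism
$h:W\to X''$. By the negativity lemma $h^*P''=P+G$, where $G$ is
effective and $h$-exceptional. Let $R\subseteq S$ be a general very
ample curve, and let $\tilde R\subseteq W$ be its strict transform.
Then $\tilde R$ is not contained in the support of $G$, and so
$$P''\cdot R=P\cdot\tilde R+G\cdot\tilde R\ge0.$$
Since $R$ maps onto $Z$, we get $P'\cdot Z\ge0$.
\end{proof}

\begin{thm}\label{crit}
For every primitive $v\in C\cap N$ we have
$$\ord_v\big(\Env(D)-L\big)=u_\tau(v)-\varphi_L(v).$$
The divisor $D$ has a Zariski decomposition if and only if $u_\tau$ is
linear on the cones of some subdivision.
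\end{thm}

\begin{proof}
If $P$ is nef and $\R$-Cartier with trace $D$, then $u_P\le u_\tau$ by
Lemma \ref{cartier}. Conversely, let $f$ be a convex $\tau$-equivariant
function which is linear on the cones of a subdivision with model $X'$.
Consider the divisor
\begin{equation}\label{Pf}
P_f=L+\sum_w(f-\varphi_L)(w)\,E_w
\end{equation}
on $X'$, where $L$ is pulled back and $w$ runs over representatives of
the orbits of ray generators. By Lemma \ref{dict} it is nef over $Y$.
Its trace is $D$, and $u_{P_f}=f$. Lemma \ref{approx}, applied to
$\varphi=\varphi_L-c\chi$ with $c\gg0$, now gives the formula.

If $\Env(D)$ is $\R$-Cartier, then $u_\tau$ is linear on the cones of a
subdivision, by the formula and Lemma \ref{cartier}. Conversely, assume
that $f=u_\tau$ is linear on the cones of a subdivision with model
$X'$. Let $P$ be any nef $\R$-Cartier $b$-divisor with trace $D$. Its
trace on $X'$ is at most $P_f$, so $P\le P_f$ by the negativity lemma.
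Thus $\Env(D)=P_f$.
\end{proof}

Changing $\tau$ by a coboundary changes $u_\tau$ by a linear form. So
the existence of a Zariski decomposition depends only on the class of
$D$ in $\Cl(Y)$.

\section{Cusps over quadratic cones}

In this section $C$ is the positive cone of a quadratic form. The group
$\G$ preserves this form, $\Omega$ is the Klein model of the hyperbolic
plane, and $\Sigma$ is a hyperbolic surface. The space $H^1(\G,M_\R)$
has dimension $6g-6$.

Let $\mu\in\ML(\Sigma)$. We lift $\mu$ to $\Omega$ and choose a base
point $o$ outside its support. For a leaf $l$, let $n_l\in M_\R$ be the
unit form which vanishes on $l$ and is negative at $o$. Put
$$u_\mu(v)=\int\max\big(n_l(v),0\big)\,d\mu(l).$$
Only the leaves separating $v$ from $o$ contribute. The function
$u_\mu$ is convex. It is equivariant for the cocycle
$$\tau(\mu)_\gamma=-\int n_l\,d\mu(l),$$
where the integral is taken over the leaves separating $o$ from
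$\gamma o$. We use the following theorem; see \cite[\S3]{Me} and
\cite[Ch.\ 3]{BB}.

\begin{thm}[Mess]\label{mess}
The map $\mu\mapsto[\tau(\mu)]$ is a homeomorphism from $\ML(\Sigma)$
onto $H^1(\G,M_\R)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main2}(a)]
The homeomorphism is given by \ref{model} and Theorem \ref{mess}. Let
$\tau=\tau(\mu)$. We claim that $u_\tau=u_\mu$. Every point of $\Omega$
lies on a leaf or in a complementary region of $\mu$. The closure of
such a piece is the convex hull of its points on $\partial\Omega$, and
$u_\mu$ is linear on it. The convex function $u_\tau$ has the same
boundary values as $u_\mu$. Hence $u_\tau\le u_\mu$ on each piece. The
opposite inequality holds because $u_\tau$ is the greatest convex
$\tau$-equivariant function.

The support of $\mu$ is exactly the set of points near which $u_\mu$ is
not linear. If $u_\mu$ is linear on the cones of a subdivision, then a
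compact subset of $\Omega$ meets only finitely many leaves. So $\mu$ is
a weighted multicurve.

Conversely, let $\mu$ be a weighted multicurve. Its leaves form a
locally finite family of axes. The axis of $\gamma$ is cut out by a
generator of $\ker(\gamma-1)\subseteq M_\R$, which is a rational line.
Hence $u_\mu$ is linear on the cones of a subdivision. The stated
equivalence now follows from Theorem \ref{crit}.

Weighted multicurves are dense in $\ML(\Sigma)$ by Thurston's theorem;
see \cite{PH}. There are countably many multicurves, each with at most
$3g-3$ components, and $\tau(\mu)$ is linear in the weights. So the
corresponding classes lie in a countable union of proper linear
subspaces.
\end{proof}

\section{Cusps over other cones}

Part (a) gives real divisors without Zariski decomposition. Since the
exceptional set is dense, it does not by itself give integral ones. For
non-quadratic cones there is an obstruction which is stable under
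perturbation.

\subsection{An open obstruction}
Let $\gamma\in\G$ be a primitive element whose axis $A$ projects to a
{\em simple} closed geodesic. Assume that $\lambda_2\ne1$, in the
notation of \ref{hyp}. Replacing $\gamma$ by $\gamma^{-1}$ if
necessary, we may assume that
$$\lambda_2<1.$$
The operator $\gamma-1$ is invertible on $M_\R$. So each class in
$H^1(\G,M_\R)$ contains exactly one cocycle with $\tau_\gamma=0$, and
we identify the class with this cocycle. Then $g_\tau$ and $u_\tau$ are
$\gamma$-invariant. In particular $g_\tau(e_1)=g_\tau(e_3)=0$, because
$\lambda_1>1>\lambda_3$. Put
$$\cU=\{\tau\ :\ g_\tau>0\mbox{ on }
\partial C\setminus(\R_{\ge0}e_1\cup\R_{\ge0}e_3)\}.$$

\begin{prop}\label{obstr}
The set $\cU$ is an open convex cone in $\Cl(Y)$. No divisor with class
in $\cU$ has a Zariski decomposition.
\end{prop}

\begin{proof}
The group $\langle\gamma\rangle$ acts cocompactly on the complement of
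the two endpoints of $A$ in $\partial\Omega$. So the condition defining
$\cU$ can be checked on a compact set. Since $g_\tau$ is linear in
$\tau$, the first assertion follows.

Let $\tau\in\cU$ and $u=u_\tau$. The zero form occurs in \eqref{utau},
so $u\ge0$. By convexity $u=0$ on $A$. Let $w\in C$ be a point off $A$.
Choose a linear form $\ell$ with $\ell(w)>0$, $\ell(e_1)<0$ and
$\ell(e_3)<0$. The subset $\{\ell\ge0\}$ of $\partial\Omega$ is compact
and avoids the endpoints of $A$. Hence $\delta\ell\le g_\tau$ for small
$\delta>0$, and so $u(w)>0$. Thus $u$ vanishes exactly on $A$.

Suppose that $u$ is linear on the cones of a subdivision. Take a point
$v$ of $A$ and a maximal cone containing it. On this cone $u$ coincides
with a linear form $m$. We have $m\ne0$ and $m(v)=0$, and $m\le u$ by
convexity. So $m\le0$ on $A$, with equality at an interior point. It
follows that $m=c\ell_2$ with $c\ne0$. By the invariance of $u$,
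$$c\lambda_2^n\ell_2=m\circ\gamma^n\le u\qquad
\mbox{for all }n\in\Z.$$
Letting $n\to-\infty$ at a point of $C$ where $c\ell_2>0$, we get a
contradiction. Theorem \ref{crit} ends the proof.
\end{proof}

\subsection{Bending along spiralling geodesics}\label{spiral}
It remains to show that $\cU$ is nonempty. The translates of $A$ are
pairwise disjoint and form a locally finite family. There are
translates on both sides of $A$. Fix a side, and choose on it a
translate $kA$, $k\in\G$, which is not separated from $A$ by another
translate. Let $B$ be the open chord from $e_1$ to $ke_1$. It lies in
the component of $\Omega\setminus\G A$ between $A$ and $kA$. Hence no
translate of $B$ meets $A$. Let $b\ne0$ be a linear form vanishing on
$B$.

\begin{lem}\label{sum}
For every compact set $K\subseteq\Omega$ we have
$$\sum_{h\in\G,\ hB\cap K\ne\emptyset}\|b\circ h^{-1}\|<\infty.$$
\end{lem}

\begin{proof}
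Write $\xi=ke_1=\sum\xi_ie_i$. Then $\xi_3>0$ by \ref{hyp}. Consider
the half $B_1$ of $B$ formed by the points $e_1+s\xi$ with $0<s\le1$.
Given $s$, choose $n\ge0$ with
$(\lambda_3/\lambda_1)^{n+1}<s\le(\lambda_3/\lambda_1)^n$. We have
$$\lambda_1^n\gamma^{-n}(e_1+s\xi)=(1+s\xi_1)e_1
+s\Big(\frac{\lambda_1}{\lambda_2}\Big)^n\xi_2e_2
+s\Big(\frac{\lambda_1}{\lambda_3}\Big)^n\xi_3e_3.$$
As $s\to0$, the middle coefficient tends to zero, and these points
accumulate on a compact segment of $A$. Therefore
$B_1\subseteq\bigcup_{n\ge0}\gamma^nK_0$ for some compact set
$K_0\subseteq\Omega$.

If $hB_1$ meets $K$, then $h=f\gamma^{-n}$, where $n\ge0$ and $f$
belongs to the finite set $\{f\in\G:fK_0\cap K\ne\emptyset\}$. Since
$b(e_1)=0$, the form $b$ is a combination of $\ell_2$ and $\ell_3$. So
$$\|b\circ h^{-1}\|=\|b\circ\gamma^n\circ f^{-1}\|=O(\lambda_2^n),$$
and these terms have a finite sum. For the other half of $B$, apply the
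same argument to the chord $k^{-1}B$, which joins $e_1$ to $k^{-1}e_1$,
and to the form $b\circ k$.
\end{proof}

\begin{prop}\label{nonempty}
The cone $\cU$ is nonempty.
\end{prop}

\begin{proof}
For $h\in\G$ let $b_h=\pm\,b\circ h^{-1}$, with the sign chosen so that
$b_h<0$ on $A$. Put
$$w=\sum_{h\in\G}\max(b_h,0).$$
A term is nonzero at $v$ only if $hB$ meets the segment joining $v$ to
a fixed point of $A$. By Lemma \ref{sum} the series converges locally
uniformly on $C$. So $w$ is a convex function.

Let $f\in\G$. We have $b_h\circ f^{-1}=\pm b_{fh}$, and the sign is
negative exactly when $fhB$ separates $A$ from $fA$. Since
$\max(-x,0)=\max(x,0)-x$, it follows that
$$w\circ f^{-1}-w=-\sum b_{h'},$$
where $h'$ runs over the elements such that $h'B$ separates $A$ from
$fA$. All these chords meet one compact segment. By Lemma \ref{sum} the
right-hand side converges to a linear form $\tau_f$. Thus $w$ is
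$\tau$-equivariant for a cocycle $\tau$, and $\tau_\gamma=0$.

By Lemma \ref{boundary}, $g_\tau$ is the boundary value of $w$. So
$g_\tau\ge\max(b_h,0)$ for every $h$. Let $\eta$ be a point of the open
arc of $\partial\Omega$ on the chosen side of $A$. The chord
$\gamma^{-n}B$ joins $e_1$ to $\gamma^{-n}ke_1$, and the latter point
tends to $e_3$ along this arc. For large $n$ the chord therefore
separates $\eta$ strictly from $A$. Hence $g_\tau(\eta)>0$.

Repeating the construction on the other side of $A$ gives a second
cocycle $\tau'$. Then $\tau+\tau'\in\cU$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(b)]
If $C$ is not quadratic, then $\G$ is Zariski dense in $\SL_3$ by a
theorem of Benoist \cite{Be}. So there is $\gamma\in\G$ with
$\det(\gamma-1)\ne0$, and we may take it primitive. By Scott's theorem
\cite{Sc}, its closed geodesic lifts to a simple closed geodesic on
some finite cover of $\Sigma$. We replace $\G$ by the group of this
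cover, which contains $\gamma$, and apply Propositions \ref{obstr} and
\ref{nonempty}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Theorem \ref{main2}(b) to the cone of Example \ref{exs}(2). By
\ref{fan}, the cusp is an isolated log canonical singularity with
Cartier canonical divisor. The open cone $\cU$ contains rational
classes. By \ref{model} it contains the class of an integral Weil
divisor.
\end{proof}

\subsection{Projective threefolds}
The local obstruction passes to a compactification.

\begin{cor}\label{global}
There are a smooth projective threefold $V$ and a nonempty open subcone
of its big cone such that no $\R$-divisor with class in this subcone
has a birational Zariski decomposition.
\end{cor}

\begin{proof}
Take $Y$ and $\cU$ as in Theorem \ref{main2}(b). Let $\bar Y$ be a
projective completion of $Y$ which is smooth off $y$, and extend $\pi$
to a resolution $V\to\bar Y$ which is an isomorphism off $y$. Consider
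the $\R$-divisors $L$ on $V$ such that
\begin{enumerate}[\rm (i)]
\item the class of $\pi_*L$ in $\Cl(Y)$ lies in $\cU$;
\item $-L$ is ample over $\bar Y$;
\item $H=L-cF$ is ample for some $c>0$, where $F$ is as in \ref{fan}.
\end{enumerate}
Their classes form an open cone, and they are big by (iii). The cone is
nonempty. Indeed, start with any divisor satisfying (i). Adding a large
multiple of $F$ gives (ii), and then subtracting a large multiple $cF$
gives a divisor which is ample over $\bar Y$. Adding the pullback of a
sufficiently ample divisor on $\bar Y$ gives (iii).

Let $\tau$ be the cocycle of $\varphi_L$, and put
$\varphi_H=\varphi_L-c\chi$. By (ii) the function $\varphi_L$ is
concave. So $u_\tau-\varphi_L$ is convex and vanishes on $\partial C$,
whence $u_\tau\le\varphi_L$.

Let $f\ge\varphi_H$ be a function given by Lemma \ref{approx}, and let
$P_f$ be the divisor \eqref{Pf} on the corresponding modification of
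$V$. Since $\varphi_H\le f\le\varphi_L$, we have $H\le P_f\le L$, and
$P_f-H$ is supported over $y$. The divisor $P_f$ is nonnegative on the
curves over $y$, because $f$ is convex. It is nonnegative on all other
curves, because $H$ is nef and $P_f-H$ is effective. So $P_f$ is nef.

Suppose that there is a greatest nef divisor $P\le L$, as in
\S\ref{projset}. Then $P\ge P_f$ for all such $f$. In particular
$H\le P\le L$, so $P$ has the same trace on $Y$ as $L$. By Lemma
\ref{approx} we have $u_P\ge u_\tau$. By Lemma \ref{cartier} we have
$u_P\le u_\tau$, and $u_P$ is linear on the cones of a subdivision.
By Theorem \ref{crit} the divisor $\pi_*L$ on $Y$ has a Zariski
decomposition. This contradicts (i) and Proposition \ref{obstr}.
\end{proof}

Our methods leave two points unsettled.

\begin{ques}
1. Let $C$ be quadratic. Does every class in $H^1(\G,M_\Q)$ come from a
weighted multicurve? Equivalently, does every integral divisor on such
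a cusp have a Zariski decomposition?

2. Let $C$ be non-quadratic. Are the classes with a Zariski
decomposition nowhere dense in $\Cl(Y)$?
\end{ques}

\end{document}
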